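# A Polynomial Kernel for Planar Vertex Deletion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Planar Vertex Deletion asks whether a graph can be made planar by deleting at most $k$ vertices. We prove that it has a deterministic polynomial kernel parameterized by $k$. Previously only an approximate kernel of polynomial size was known. The main new tool is a flow lemma for general graphs, which also shows that edge multicut-mimicking networks of polynomial size exist.

## 1. Introduction

For a finite family $\mathcal F$ of graphs, $\mathcal F$-Minor Deletion asks whether deleting at most $k$ vertices destroys all minors from $\mathcal F$. Fomin, Lokshtanov, Misra and Saurabh [5] gave a polynomial kernel whenever $\mathcal F$ contains a planar graph. For the other families the question is a major open problem, recently restated in [2, 6]. Its central case is $\mathcal F=\{K_5,K_{3,3}\}$, that is, Planar Vertex Deletion, which was already posed in [4]. The best previous results for this case are the following.

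- The algorithm of Jansen, Lokshtanov and Saurabh [8] implies an exact kernel of size $2^{O(k\log k)}$.
- Jansen and Włodarczyk [11] gave a 510-approximate kernel of polynomial size. Bougeret, Brandwein and Sau [2] extended it to smaller parameters.
- Exact polynomial kernels are known for structural parameters such as the distance to bounded treedepth [9].

**Theorem 1.** *Planar Vertex Deletion has a deterministic kernel of size $k^{O(1)}$.*

The proof rests on an exact sparsifier. For a graph $H$ with a set $T$ of *terminals*, a *context* is a graph $K$ with $V(K)\cap V(H)\subseteq T$.

**Theorem 2.** *Given a planar graph $H$, terminals $T$, and a tree decomposition of width $w$, one can compute in polynomial time a graph $H'$ of size $(|T|+w)^{O(1)}$ and a set $Z$ with $T\subseteq Z\subseteq V(H')$, such that the following holds for every context $K$. The least number of vertices of $H$ whose deletion makes $H\cup K$ planar equals the least number of vertices of $Z$ whose deletion makes $H'\cup K$ planar. (Both may be infinite.)*

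For families of connected graphs, [2, Theorem 1] lifts a polynomial kernel in the size of a given solution to one in the size of a given modulator to bounded elimination distance to $\mathcal F$-minor-free graphs. Theorem 1 therefore gives:

**Corollary 3.** *For every fixed $\eta$, Planar Vertex Deletion has an exact polynomial kernel in the size of a given modulator to graphs of elimination distance at most $\eta$ to planarity.*

Our method has a second consequence. Wahlström [20] constructed multicut-mimicking networks of quasipolynomial size, and the existence of polynomial-size ones is listed as open in [21].

**Theorem 4.** *For every multigraph whose terminals have total degree $k$, there is a multigraph on the same terminals, with $k^{O(1)}$ edges, in which every partition of the terminals has the same minimum edge multiway cut size.*

Our exponents are very large. Theorem 4 is existential, so it does not give a kernel for Multiway Cut. We do not settle $\mathcal F$-Minor Deletion for general $\mathcal F$.

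**Outline.** The main case is a graph drawn in a disc with its terminals on the boundary. We describe a solution by a tiling of the disc into pieces that stay flat when the graph is re-embedded. A flow computation finds a *core* in which every such tiling consists of shortest paths and a bounded number of other features. These features can be enumerated. The flow argument tolerates constant-factor losses, so exact optimization is needed only in the enumeration.

Reducing to discs and isolating a core of shortest paths follows the Steiner tree sparsifier of Pilipczuk, Pilipczuk, Sankowski and van Leeuwen [16]; see also [10]. Passing to a densest region and separating large parts from small ones follows Wahlström [20]. Section 7 adapts modulator arguments from [5, 11].

## 2. Preliminaries

"Compute" means compute in deterministic polynomial time. We write $\delta U$ for the set of edges leaving $U$, and $e(U,W)$ for the number of edges between $U$ and $W$.

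### Planarity

We use the following standard facts [1]. A *bridge* of a cycle $C$ is a chord, or a component of the graph minus $C$ together with its edges to $C$. Two bridges *avoid* each other if one has at most one attachment, or if all attachments of one lie on a closed arc between consecutive attachments of the other. Otherwise they *overlap*. Overlapping bridges lie on opposite sides of $C$ in every embedding. Conversely, a bridge whose union with $C$ is planar can be added on any side where it avoids all bridges already drawn.

A 3-connected planar graph has a unique embedding up to reflection. Planarity is preserved by gluing along a vertex, an edge, or a cycle that is facial in both graphs. The *rotation* at a vertex is the cyclic order of its edges. Euler's formula gives:

**(E)** If a planar bipartite graph has classes $P,N$ and the nodes of $P$ have distinct neighbourhoods, then it has $O(|N|)$ edges and $|P|=O(|N|+1)$.

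### Cited results

**(T1)** Given an instance $(G,k)$ of Planar Vertex Deletion, one can in polynomial time either solve it or compute an equivalent instance $(G',k')$, with $k'\le k$, and a tree decomposition of $G'$ of width $k^{O(1)}$. This is the first stage of [11] ("Finding a size-$k^{O(1)}$ planar modulator"). That stage removes only irrelevant and necessary vertices, and is exact.

**(T2)** Disjoint Paths with a fixed number of paths is solvable in polynomial time [17]. Also, for bounded $|T|$ one can compute an invariant of $(H,T)$ that takes finitely many values and determines, for every $S\subseteq T$ and context $K$, whether $(H\cup K)-S$ is planar. The bounded-size rooted minors of the graphs $H-S$ form such an invariant [17].

**(T3)** One can compute a tree decomposition of adhesion at most two in which no bag contains another, and every torso is a minor of the graph that is 3-connected or has at most three vertices [7].

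**(T4)** The *radial graph* of a plane graph is its vertex–face incidence graph. For a 3-connected plane graph, the radial faces are quadrilaterals, one for each edge. If the treewidth is at most $w$, one can compute a *sphere-cut decomposition* [19, 3]. This is a tree with inner degrees three whose leaves are the quadrilaterals, such that the two sides of each tree edge are the two sides of a radial cycle of length at most $2w+2$.

**(T5)** For fixed $r$, in a planar graph of sufficiently large treewidth one can compute an $r$-wall [18].

**(T6)** If $H$ is planar and $H-X$ has bounded treewidth, one can compute a partition $V_0\supseteq X,V_1,\dots,V_p$ of $V(H)$ with $|V_0|+p=O(|X|+1)$, such that $N(V_i)\subseteq V_0$ and $|N(V_i)|=O(1)$ for $i\ge1$ [12].

We also use a standard greedy argument.

**Lemma 5.** *Let a graph be given with a tree decomposition of width $w$. Let $\mathcal P$ be a polynomial-time property of connected vertex sets that passes to connected supersets. Given $p$, one can compute either $p$ disjoint connected sets with $\mathcal P$, or at most $p(w+1)$ vertices meeting all such sets.*

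*Proof.* Root the decomposition. Take a lowest node whose subtree contains such a set among the remaining vertices. Record the set and the node's bag, discard all vertices in the subtree, and repeat. The recorded sets are disjoint. If the process ends, the recorded bags meet all such sets. ∎

### Tight sets

Order the $n$ vertices of $H$ and give the $i$th one weight $2^{n+1}+2^i$. Smaller sets are then lighter, and distinct sets have distinct weights.

Given a context $K$, a *solution* is a set $S\subseteq V(H)$ with $(H\cup K)-S$ planar. Call $S$ *tight* if, for some context, it is the lightest solution containing $S\cap T$. A *cover* of $(H,T)$ is a set containing all tight sets. If $H$ is planar, every tight set has size at most $|T|$, because $T$ is a competing solution.

A *piece* of $(H,T)$ is a pair $(H_1,T_1)$ with $H_1\subseteq H$ such that every vertex of $H_1-T_1$ lies outside $T$ and has all its edges in $H_1$. A tight set $S$ restricts to a tight set of each piece: use the rest of $(H\cup K)-S$ as the context. So if some pieces together contain all vertices, the union of their covers is a cover.

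## 3. The flow lemma

**Lemma 6.** *For all integers $\kappa,\lambda\ge1$ there are constants $c_0,d$ with the following property. Let $(V,E)$ be a connected multigraph with a node $o$ of degree $L\ge2$ and $m\ge1$ marked nodes other than $o$. Let $\mu(U)$ count the marked nodes in $U$. Suppose that, for some $c\ge c_0$,*
$$\mu(U)\le m\,(|\delta U|/L)^c\qquad\text{for all }U\subseteq V\setminus\{o\}.\tag{1}$$
*Then one can compute a connected set $W\ni o$ with $\mu(W)\le m/2$ and $|\delta W|\le L^d$, such that*
$$e(A\setminus W,\,W)\le16\lambda$$
*for every $A\subseteq V\setminus\{o\}$ that satisfies both of these conditions:*

- *(a) $A$ has a partition into sets $A_i$ with $|\delta A_i|\le L/2$ and $\sum_i|\delta A_i|\le\kappa L$.*
- *(b) For every $W'\ni o$, we have $e\big(A\setminus W',\,V\setminus(A\cup W')\big)\le\lambda\big(e(A\setminus W',W')+1\big)$.*

*Proof.* Put
$$\tau=\frac1{4\lambda},\qquad\rho=1-\frac1{2\lambda},\qquad\theta_j=\frac{\tau^j}{L},\qquad\beta_j=\kappa L\rho^{j-1}.$$
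Let $h\ge1$ be least with $\beta_h\le8\lambda$. Then $h=O(\log L)$.

*Construction.* Consider flows $f$, antisymmetric on oriented edges, in which $o$ emits one unit, each marked node absorbs between $0$ and $2/m$, and other nodes absorb nothing. By linear programming, find one minimizing
$$\sum_{e\in E}\sum_{j=1}^h(4|E|)^{-j}\max(0,|f(e)|-\theta_j).$$
A marked node is *unsaturated* if it absorbs less than $2/m$. Let $W_j$ be the set of nodes that cannot reach an unsaturated node along arcs with $f<\theta_j$. Then $W_1\subseteq\dots\subseteq W_h$ and $\mu(W_j)\le m/2$. Moreover:

- (i) Every arc leaving $W_j$ has $f\ge\theta_j$.
- (ii) Every arc whose tail is outside $W_j$ has $f\le\theta_j$.

Statement (i) follows from the definition. For (ii), suppose an arc with tail $u\notin W_j$ has $f>\theta_j$. This arc lies on no cycle of positive flow, since cancelling flow around it would lower the objective. So it begins a path of positive flow ending at a node with positive absorption. Remove a small amount $\varepsilon$ along this path, and send $\varepsilon$ from $u$ to an unsaturated node along a path of arcs with $f<\theta_j$. The first step saves at least $\varepsilon(4|E|)^{-j}$. The second costs at most $\varepsilon|E|\sum_{i>j}(4|E|)^{-i}$, which is less. This contradiction proves (ii).

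Some arc leaving $o$ carries at least $1/L>\theta_j$, so $o\in W_j$. By (i), every component of $W_j$ has positive net outflow, so $W_j$ is connected. Also by (i), $|\delta W_j|\le1/\theta_j$. We output $W=W_h$. It satisfies $|\delta W|\le L^d$ for some $d=d(\kappa,\lambda)$.

*Analysis.* Fix $A$ and put
$$U_j=A\setminus W_j,\quad a_j=e(U_j,W_j),\quad b_j=|\delta U_j|-a_j,\quad s_j=\frac{2\mu(U_j)}{m\theta_j}.$$
The edges counted by $b_{j+1}$ are among those counted by $b_j$. Flow conservation on $U_j$, together with (i) and (ii), gives
$$a_j\le b_j+s_j,\qquad\text{and for }j<h,\qquad a_j\le(b_j-b_{j+1})+\tau b_{j+1}+s_j.\tag{2}$$

Let $\eta=\tau\rho/(16\lambda)$. Choose $j_0\ge1$ such that $3\kappa\rho^{j-2}\le\rho^{j/2}$ for all $j>j_0$. Choose $c_0$ such that $\rho^{c_0/2}\le\eta$ and $2^{1-c_0}\kappa\le\eta^{j_0}$. We prove by induction on $j$ that
$$b_j\le\beta_j,\qquad\mu(U_j)\le\eta^jm,\qquad a_j\le2\beta_j.$$

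Condition (a) gives $b_1\le\beta_1$. For $j\le j_0$, (a) and (1) give
$$\mu(U_j)\le\mu(A)\le2^{1-c}\kappa m\le\eta^jm.$$
For $j>j_0$, the induction hypothesis and (1) give
$$\mu(U_j)\le\mu(U_{j-1})\le m(3\beta_{j-1}/L)^c\le m\rho^{jc/2}\le\eta^jm.$$
In both cases $s_j\le\beta_j/(8\lambda)$, so (2) gives $a_j\le2\beta_j$.

If $j<h$, then $1\le\beta_j/(8\lambda)$, and (b) gives $a_j\ge b_j/\lambda-1$. By (2),
$$(1-\tau)b_{j+1}\le\Big(1-\frac1\lambda\Big)b_j+1+s_j\le\Big(1-\frac3{4\lambda}\Big)\beta_j\le(1-\tau)\beta_{j+1}.$$
This completes the induction. Finally, $a_h\le2\beta_h\le16\lambda$. ∎

## 4. Re-embedding a plane graph

**Lemma 7.** *Let $J$ be a plane graph with terminals $T$ on its outer face, and let $K$ be a context with $J\cup K$ planar. There are a set $F$ with $T\subseteq F\subseteq V(J)$ and $|F|=O(|T|)$, and an embedding of $J\cup K$, such that on each component of $J-F$ the rotations are either all as in $J$ or all reversed.*

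*Proof.* Keep only the terminals and the paths between terminals. Each omitted part attaches at no more than one vertex. At the end it can be put back, mirrored if necessary, in its original angle, or anywhere if it attaches at $F$ or not at all.

Consider the incidence forest of blocks, cut vertices and terminals. Its leaves are terminals. Let $F_0$ consist of the terminals, the vertices of degree at least three in this forest, and the neighbours of blocks of degree at least three. Cutting at $F_0$ splits $J$ into parts of two kinds: chains of blocks with two vertices of $F_0$, and single blocks with at least three. The total number of incidences between parts and $F_0$ is $O(|T|)$.

In each part, the vertices of $F_0$ lie on the outer face. Indeed, each is joined to a terminal by a possibly trivial path that otherwise avoids the part.

Start from any embedding of $J\cup K$. We redraw the parts one at a time, preserving rotations outside the current part. A chain is redrawn, with its original embedding, in a thin neighbourhood of one of its paths between its two vertices of $F_0$.

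Now consider a block $P$ with outer cycle $C$ and $t\ge3$ vertices of $F_0$. Call the $C$-bridges in $P$ *inner*, and the other $C$-bridges of $J\cup K$ *outer*. Outer bridges attach only at $F_0$. A *site* is a vertex of $F_0\cap C$ or a component of $C-F_0$. The *signature* of an inner bridge is the set of sites where it attaches. A bridge is *local* if its signature has size one.

By (E), the distinct signatures have total size $O(t)$. Two inner bridges cannot share a signature of size at least three, since adding a vertex outside $C$ would give a planar graph with a $K_{3,3}$ minor.

For each nonlocal signature $\sigma$ and each component $Q\in\sigma$ of $C-F_0$, let $I$ be the shortest subpath of $Q$ containing all attachments on $Q$ of bridges with signature $\sigma$. Put both ends of $I$ into $F$, along with $F_0$. This uses $O(t)$ vertices.

No nonlocal bridge of another signature attaches in the interior of $I$. To see this, join the ends of $I$ through one bridge of signature $\sigma$, or through two such bridges and their only other site $Q'$. The resulting cycle encloses any other bridge attached in the interior of $I$. It confines that bridge's signature to $\{Q\}$ in the first case and to $\{Q,Q'\}$ in the second.

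Consequently each component of $C-F$ meets nonlocal bridges of at most one signature. Also, a local bridge cannot attach on both sides of an attachment of a nonlocal bridge. So it meets at most one component of $C-F$.

Whether an inner bridge avoids a given outer bridge depends only on its signature, and local bridges avoid all outer bridges. We assign sides of $C$ as follows:

- All nonlocal bridges of one signature get the side currently occupied by one of them.
- Each component of $C-F$ gets the side of the nonlocal bridges it meets.
- Each local bridge gets the side of the component it meets.

Choices not determined by these rules are arbitrary. Draw the inner bridges on their assigned sides as in $J$, mirrored on one side. Reinsert the outer bridges on their old sides with their old rotations. This is possible because each avoids everything else on its side. Each component of $P-F$ is now incident with bridges on one side only, so its rotations are all original or all reversed. ∎

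## 5. Graphs in a disc

A *patch* is a 2-connected bipartite plane graph $R$ whose inner faces, called *cells*, are bounded by 4-cycles. It fills a closed disc $D$. Its *perimeter* $L\ge4$ is the length of $\partial D$. We call the nodes of one colour class *vertices* and the others *face nodes*.

Joining the two vertices of each cell by a diagonal gives a plane graph $H$. Its terminals $T$ are the vertices on $\partial D$. Every cycle of $R$ bounds a patch, which is a piece of $(H,T)$.

**Proposition 8.** *For a patch of perimeter $L$ one can compute a cover of size $L^{O(1)}$.*

We regard sets of faces of $R$ as node sets of the dual graph, where $o$ is the outer face. We identify $\delta U$ with the corresponding edges of $R$.

The *hull* of a connected set $U$ of cells is obtained by adding all components of its complement that do not contain $o$. The hull and its complement are both connected. So the hull is a disc bounded by a cycle contained in $\delta U$. For a disc $B$, let $B^\circ$ be the set of vertices in its interior, and $V(\partial B)$ the set of vertices on its boundary.

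### 5.1 Tilings

Fix a tight set $S$ and a context $K$ witnessing this, and remove $S$ from $K$. Vertices outside $S$ are *live*.

Let $\partial D\subseteq\Gamma\subseteq R$. A graph drawn in $D$ *respects* $\Gamma$ if it meets $\Gamma$ only in its own vertices, and only at positions of live vertices. Call $\Gamma$ *valid* if every graph respecting $\Gamma$ remains planar when $K$ is attached at the terminals.

The graph $R$ is valid. Indeed, filling its cells only glues planar graphs to $(H-S)\cup K$ along an edge, a vertex, or nothing. Fix an inclusion-minimal valid $\Gamma$. It is used only in the analysis.

We use the following redrawing principle.

**(R)** Let a cycle of $R$ bound a disc $B'$ containing a face $B$ of $\Gamma$. A graph drawn in $B'$ that meets $\partial B'$ only in vertices incident with $B$ can be redrawn in $B$, with those vertices fixed.

To see this, join those vertices by a star in $B$ and thicken it to a disc. They have the same cyclic order on this disc as on $B'$.

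**Lemma 9.**

1. *If a cycle of $\Gamma$ encloses a face incident with all live vertices of the cycle, then it bounds that face.*
2. *$\Gamma$ is 2-connected. Its closed inner faces, called* tiles, *are therefore discs.*
3. *Every vertex of $S$ lies on $\Gamma$.*
4. *If a cycle of $R$ bounds a disc $B'$ containing a tile $B$, then $(S\setminus B'^\circ)\cup\big(V(\partial B')\setminus V(\partial B)\big)$ is a solution containing $S\cap T$.*

*Proof.* (1) By (R), deleting everything strictly inside the cycle keeps $\Gamma$ valid.

(2) Consider the block containing $\partial D$, and a cycle bounding one of its inner faces. Every bridge inside this cycle has at most one attachment. So one face of $\Gamma$ inside it is incident with the whole cycle, and part 1 applies.

(3) Restoring a vertex of $S$ outside $\Gamma$ gives a graph respecting $\Gamma$, and hence a lighter solution.

(4) After deleting the stated set, the part of $H$ in $B'$ meets $\partial B'$ only in live vertices of $\partial B$. Redraw it in $B$ by (R). The resulting drawing respects $\Gamma$. ∎

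Let $M$ be the plane incidence graph between the tiles and the live vertices of $\Gamma$.

**Lemma 10.** *If $Y\subseteq V(M)$ contains no terminal, then $|Y|=O(|N_M(Y)|+1)$. Moreover, any two tiles share $O(1)$ live vertices.*

*Proof.* We first show that distinct tiles $B_1,B_2$ have distinct neighbourhoods. Suppose they have the same one. If it has at least two vertices, the outer cycle of $\partial B_1\cup\partial B_2$ contradicts Lemma 9(1). Otherwise, choose a tile $B$ sharing an edge with $B_1$, taking this edge at the live vertex of $B_1$ if there is one. The hull of $B\cup B_1$ contradicts Lemma 9(1).

By (E), it now suffices to bound the number of vertices in $Y$. Group the components of $M[Y]$ by their neighbourhoods. Contracting one component per group and applying (E) shows that these neighbourhoods have total size $O(|N_M(Y)|)$. So it suffices to show that a group $Y'$ with neighbourhood $N'$ contains $O(|N'|)$ vertices.

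The set $N'$ is not a single tile $B$. Otherwise $B$ and the tiles of $Y'$ would form a connected set of cells, larger than $B$, with every vertex of $Y'$ in its interior. Its hull would contradict Lemma 9(1).

Let $M_1$ consist of $Y'\cup N'$ and the edges incident with $Y'$. Let $M_2$ consist of $M_1$ and everything drawn in its bounded faces. No tile of $N'$ is a cut node of $M_1$, because another node of $N'$ is adjacent to every component of $M[Y']$. So at each such tile, the edges of $M_2$ are consecutive in the rotation of $M$.

Build a graph $\widehat M$ by drawing a wheel inside each tile and joining each live vertex of the tile to its own rim vertex, in cyclic order. Use extra rim vertices if fewer than three are needed. This graph respects $\Gamma$, so $\widehat M\cup K$ is planar.

Let $J\subseteq\widehat M$ correspond to $M_2$. For a tile of $N'$ with edges outside $M_2$, include only the sector of its wheel spanned by its edges in $M_2$. The terminals of $J$ are:

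- the hub and the extreme rim vertices of each such sector;
- the vertices of $N'$ on the outer face of $M_2$.

There are at most $3|N'|$ terminals. They lie on the outer face of $J$, and the rest of $\widehat M\cup K$ attaches only at them. Apply Lemma 7 to obtain a set $F$ and an embedding.

Suppose a vertex $v\in Y'$ neither belongs to $F$ nor has a neighbour in $F$. Wheels have unique embeddings. So deleting the rim edges and suppressing the rim vertices gives an embedding of $M\cup K$ in which every tile node has its original rotation up to reversal. The orientation of a wheel is determined by the rotation at any rim vertex. Hence the rotations at $v$ and at its adjacent tile nodes are all original or all reversed.

Contract the edges at $v$. We obtain one node for each inner face of $\Gamma-v$. This node is joined to the angles of that face at live vertices, in the correct cyclic order up to reversal. Since $\Gamma-v$ is connected, its inner faces are open discs. Any graph drawn in one of them can be redrawn in a thin neighbourhood of the corresponding star. Thus $\Gamma-v$ is valid, a contradiction.

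Each rim vertex is adjacent to at most one live vertex. So $Y'$ contains at most $|F|=O(|N'|)$ vertices.

Finally, if two tiles share $p\ge3$ live vertices, the outer 4-cycle of the resulting $K_{2,p}$ in $M$ encloses $p-2$ of them. Apply the first statement to the nodes strictly inside this cycle. ∎

The next lemma supplies condition (b) of the flow lemma. Note that three tiles share at most two nodes, since $K_{3,3}$ is not planar.

**Lemma 11.** *For every $q$ there is a constant $\lambda_q$ with the following property. Call at most $q$ tiles* big. *Let $W\ni o$ be a set of faces of $R$, let $U$ be the set of cells neither in $W$ nor in a big tile, and let $a=e(U,W)$. Then at most $\lambda_q(a+1)$ edges of $\Gamma$ border a cell of $U$.*

*Proof.* Constants in this proof depend on $q$. Let $X$ consist of the vertices on the $a$ edges between $U$ and $W$, and the live vertices on two big tiles. By Lemma 10, $|X|=O(a+1)$. We first observe:

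$(*)$ If a vertex $v\notin X$ touches $U$ and lies on at most one big tile, then every face at $v$ belongs to $U$ or to that tile. In particular, $v$ is not a terminal.

Indeed, the faces at $v$ outside that tile are consecutive, and each is in $U\cup W$. One is in $U$, and no edge at $v$ separates $U$ from $W$.

*Live vertices and tiles.* Let $Y$ consist of the tiles contained in $U$, and the live vertices of $\Gamma$ outside $X$ that touch $U$. By $(*)$, $Y$ contains no terminal, and every neighbour of $Y$ in $M$ is a vertex of $X$, a big tile, or a tile meeting both $U$ and $W$. There are at most $a$ tiles of the last kind. By Lemma 10, $O(a+1)$ tiles contain cells of $U$, and $O(a+1)$ live vertices of $\Gamma$ touch $U$.

Every edge of $\delta U$ lies in $\Gamma$ or borders $W$. So the number $z$ of live vertices on $\delta U$ is $O(a+1)$.

*Deleted vertices.* Deleting all vertices on $\delta U$ and restoring those in the interior of $U$ gives a solution. Hence at most $z$ vertices of $S$ are interior to $U$.

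For a big tile $B$, let $B'$ be the hull of the component of $B\cup U$ containing $B$. Then $\partial B'\subseteq\partial B\cup\delta U$. Lemma 9(4) and tightness give $|S\cap B'^\circ|\le z$.

By $(*)$, every other vertex of $S$ touching $U$ lies in $X$, or lies on two big tiles and on a tile containing a cell of $U$. There are $O(a+1)$ such vertices. So $O(a+1)$ vertices of $S$ touch $U$.

*Edges.* We have shown that $O(a+1)$ vertices of $\Gamma$ touch $U$ and $O(a+1)$ tiles contain cells of $U$. By planarity there are $O(a+1)$ incidences between them. Every edge to be counted gives such an incidence, and each incidence arises from at most two edges. ∎

For distinct nodes $x,y$, let $P(x,y)$ be the lightest set that is the set of inner vertices of an $x$–$y$ path in $R$. Face nodes have weight zero.

**Lemma 12.** *Let $P$ be an $x$–$y$ path in $\Gamma$ whose inner nodes have degree two in $\Gamma$, are not live vertices, and are not on $\partial D$. Then its set of inner vertices is $P(x,y)$.*

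*Proof.* Suppose a lighter path exists, and split it at its nodes on $P$. Some resulting segment $Q$ has a lighter interior than the subpath $P_0$ of $P$ with the same ends. Otherwise, replacing all segments would give a walk that covers $P$ and is lighter than $P$.

The cycle $P_0\cup Q$ bounds a disc $\Delta$. Let $B$ be the tile along $P_0$ on the side away from $\Delta$, and let $B'$ be the hull of $B\cup\Delta$. The inner vertices of $P_0$ lie in $B'^\circ$. Every vertex on $\partial B'$ but not on $\partial B$ is an inner vertex of $Q$. So Lemma 9(4) gives a lighter solution, a contradiction. ∎

### 5.2 The core

**Lemma 13.** *There are constants $c_0,d'$ with the following property. Suppose a patch has $m\ge1$ marked cells and its dual satisfies (1) for some $c\ge c_0$. Then one can compute a set $W$ of faces with $\mu(W)\le m/2$, and a set $Y$ of at most $L^{d'}$ vertices, such that $Y$ contains every vertex of a tight set that lies on a cell outside $W$.*

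*Proof.* Lemma 11 with $q=0$ and $W=\{o\}$ shows that, for every tight set, the tiles have total perimeter at most $\kappa L$, where $\kappa$ is an absolute constant. Call a tile big if its perimeter exceeds $L/2$. There are at most $2\kappa$ big tiles.

The union $A$ of the other tiles satisfies condition (a) of Lemma 6. By Lemma 11 it satisfies (b) with $\lambda=\lambda_{2\kappa}$. Compute $W$ by Lemma 6. This set does not depend on the tight set. By Lemmas 6 and 11, only $O(1)$ edges of $\Gamma$ border a cell of $A\setminus W$.

Since $W$ is connected, each component of its complement is a disc $D'$ bounded by a cycle. These discs have total perimeter at most $L^d$. We put their boundary vertices in $Y$ and treat each $D'$ separately.

*Structure inside $D'$.* Call a node of $\Gamma$ in the interior of $D'$ *special* if it is a live vertex or has degree at least three. Each special node is one of the following:

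- an end of an edge of $\Gamma$ bordering $A\setminus W$;
- a live vertex on two big tiles;
- a node on three big tiles.

So there are $O(1)$ special nodes. Each has degree $O(1)$, because each of its edges borders $A\setminus W$ or a big tile.

The edges of $\Gamma$ inside $D'$ split into *threads*. These are paths whose ends are special or on $\partial D'$, and whose inner nodes are neither. The two ends are distinct by 2-connectivity, and Lemma 12 applies to every thread. A thread with both ends on $\partial D'$ is a *crosscut*. The number of other threads is at most an absolute constant $r$.

*Construction of $Y$.* Add $P(x,y)$ for all $x,y\in\partial D'$ with $|P(x,y)|\le L$. This accounts for all crosscuts.

A *scheme* lists at most $r$ paths by their ends and their first and last edges, and declares some of the ends that are vertices in $D'^\circ$ to be *retained*. A *realization* consists of such paths, with the following properties: they are internally disjoint, their interiors lie inside $D'$ and avoid all listed ends, and their union with $\partial D'$ is connected. Its *cost set* consists of its vertices in $D'^\circ$ that are not retained.

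Two realizations have the same *type* if a homeomorphism of $D'$ fixing $\partial D'$ pointwise maps one to the other, preserving ends and retained vertices. By connectivity, the type is determined by the rotation system, and hence by the scheme. There are polynomially many schemes and only $L^{O(1)}$ types.

For each scheme, use (T2) to search for a realization using only listed ends, face nodes, and vertices of the sets $P(x,y)$ for its listed pairs of ends. For each type, take the lightest cost set found, and add it to $Y$ if its size is at most $L$. Then $|Y|\le L^{d'}$ for a constant $d'$ independent of $c$.

*Correctness.* Fix a tight set $S$ with its graph $\Gamma$. The crosscuts divide $D'$ into closed discs. Let $D_0$ be one of them, let $F$ be the union of the other threads in $D_0$, and put $S_0=S\cap D_0^\circ$. We must show that $S_0\subseteq Y$.

With its live interior vertices retained, $F$ realizes a scheme. Its cost set is $S_0$ by Lemma 9(3). By Lemma 12, the search for this scheme succeeds and returns a cost set contained in $S_0$. So the best realization $F^*$ found for this type has a cost set $S^*$ no heavier than $S_0$.

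It suffices to show that
$$S'=(S\setminus S_0)\cup S^*$$
is a solution. Tightness and distinctness of weights then give $S^*=S_0$.

Let $\varphi$ be a homeomorphism of $D'$ taking $F^*$ to $F$, as in the definition of type. There is also a homeomorphism $\psi:D'\to D_0$ fixing $F$ and $\partial D'\cap D_0$ pointwise. To construct it, take for each crosscut bounding $D_0$ a thin lens along it inside $D_0$, meeting $F\cup\partial D'$ only at its ends. Squeeze the lens and the part of $D'$ beyond the crosscut into the lens.

Let $H_0$ be the part of $H-S'$ drawn in $D_0$. All inner vertices of crosscuts belong to $S'$. So $H_0$ meets $\partial D_0$ only at live vertices on $\partial D'$, which both maps fix. In the interior of $D'$, it meets $F^*$ only at retained vertices. Hence $\psi\varphi(H_0)$ lies in $D_0$, has the same boundary vertices as $H_0$, and meets $F$ only at positions of live vertices.

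Replacing $H_0$ by this image gives a drawing of $H-S'$ that respects $\Gamma$ and fixes the terminals. So $S'$ is a solution. ∎

### 5.3 Proof of Proposition 8

Fix an integer $c\ge\max(c_0,d'+1)$. We maintain a set of marked cells such that every vertex of every tight set lies on a marked cell. Initially all cells are marked.

Find a cycle of $R$ whose disc $\Delta$ maximizes $\mu(\Delta)/|\partial\Delta|^c$. This can be done by the method of Park and Phillips [15]. Send one unit from $o$ to each marked cell along a dual spanning tree, and give each oriented edge of $R$ the signed amount crossing it. A cycle then has value $\pm\mu$ of its disc. By dynamic programming, find a closed walk of length at most $|E(R)|$ maximizing value$/$length$^c$. One of the cycles into which it decomposes has at least the same ratio.

If the maximum ratio is at most one, then at most $L^c$ cells are marked. Their vertices form the required cover.

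Otherwise put $m=\mu(\Delta)$ and $\ell=|\partial\Delta|$, so $m>\ell^c$. For any set $U$ of cells in $\Delta$, the edge set $\delta U$ splits into edge-disjoint cycles whose discs together contain $U$. Maximality of the ratio gives $\mu(U)\le m(|\delta U|/\ell)^c$.

Apply Lemma 13 to the patch $\Delta$. Unmark its cells outside $W$, and mark one cell at each vertex of $Y$. The invariant is preserved because tight sets restrict to tight sets of $\Delta$. We remove at least $m/2$ marks and add at most $\ell^{d'}<m/4$. So the process ends in polynomial time. ∎

## 6. From discs to planar graphs

### 6.1 Rings

Let $H^+$ be a 3-connected graph drawn on the sphere. Let $\Delta_0\subset\dots\subset\Delta_n$ be discs bounded by radial cycles $\gamma_0,\dots,\gamma_n$ of length at most $\ell$, where consecutive cycles share an edge.

The *ring* of this chain is the graph $H$ formed by the edges of $H^+$ in $\Delta_n$ but not in $\Delta_0$. Its terminals are its vertices on $\gamma_0\cup\gamma_n$, so its tight sets have size at most $\ell$. Every subchain defines a piece of the ring.

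**Lemma 14.** *For a ring one can compute a cover of size $\ell^{O(1)}$.*

*Proof.* Let $I$ be the set of nodes common to $\gamma_0$ and $\gamma_n$. Every $\gamma_i$ contains $I$. We handle $|I|\ge2$ first, then $|I|=1$, then $I=\emptyset$.

If $|I|\ge2$, then $\gamma_0\cup\gamma_n$ is 2-connected. It divides the ring into $O(\ell)$ patches of perimeter $O(\ell)$, and Proposition 8 applies.

If $I=\{x\}$, splitting $x$ into two boundary nodes turns the ring into a patch. If $x$ is a face node, the graph $H$ is unchanged and we are done. If $x$ is a vertex, the cover of this patch handles the tight sets containing $x$, since they remain tight with both copies deleted.

It remains to cover the tight sets $S$ disjoint from $I$, where $I$ is empty or a single vertex. Put $i_0=0$. Let $i_{s+1}$ be the largest index whose cycle shares a node outside $I$ with $\gamma_{i_s}$, and continue until reaching $n$. These indices strictly increase. Each subring from $i_s$ to $i_{s+1}$ belongs to a case already handled.

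Take the covers and the boundary vertices of the first and last $30(\ell+1)$ subrings. If there are no other subrings, we are done.

*Separating cycles.* The cycles $\gamma_{i_s}$ and $\gamma_{i_{s+2}}$ share only $I$. Consider the faces of $H^+$ whose nodes lie on or inside the first, and those whose nodes lie on or outside the second. These are disjoint connected sets in the dual of $H^+$. A minimal dual cut between them is a cycle of $H$ that lies between the two radial cycles, separates them, and contains $I$.

Taking $s=0,4,8,\dots$ gives nested cycles $C_0,C_1,\dots$ that pairwise meet exactly in $I$. Call the subgraph between $C_{3u}$ and $C_{3u+2}$, inclusive, a *shield*, with *middle cycle* $C_{3u+1}$. Shields are disjoint outside $I$.

The overlap graph of the bridges of any cycle in $H^+$ is connected. Otherwise, moving one component to the opposite sides would give a second embedding. Since $H^+-I$ is connected, the bridges of a middle cycle within its shield correspond to its bridges in $H^+$ and have the same attachments. Therefore every embedding of a shield divides these bridges between the two sides as $H^+$ does.

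*The middle of the ring.* Fix $S$ and a witnessing context $K$, and embed $G=(H\cup K)-S$. One of the first $\ell+1$ shields and one of the last $\ell+1$ shields avoid $S$. Let $C,C'$ be their middle cycles. Let $\Omega$ be the subgraph of $H$ between them, inclusive, and $\Omega^\circ$ its set of vertices off $C\cup C'$. The set $S\setminus\Omega^\circ$ is already covered.

We claim that $S\cap\Omega^\circ$ is either empty or the lightest subset of $\Omega^\circ$ separating $C-I$ from $C'-I$ in $\Omega-I$. There are $O(\ell^2)$ choices of $(C,C')$. For each we compute this separator and keep it if it has at most $\ell$ vertices. So the claim proves the lemma.

Obtain $G_0$ from $G$ by removing the vertices and edges of $\Omega$ that are not on $C\cup C'$. Let $G_1$ be the subgraph of $G_0$ induced by $I$ and the component of $G_0-I$ containing $C-I$. Define $G_2$ likewise for $C'$.

Every $C$-bridge of $G_1$ has an attachment outside $I$. Its edge there belongs to a bridge of the shield on the side away from $\Omega$. So all $C$-bridges of $G_1$ lie on one side, and $C$ is facial in $G_1$. Likewise $C'$ is facial in $G_2$. Other components of $G_0-I$ attach at no more than one vertex and do not affect planarity.

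If $G_1\ne G_2$, gluing $G_1,\Omega,G_2$ along $C$ and $C'$ shows that $G_0\cup\Omega$ is planar. Hence $S\cap\Omega^\circ=\emptyset$.

If $G_1=G_2$, then $C'-I$ is drawn on the opposite side of $C$ from the shield's bridges in $\Omega$. Hence $S\cap\Omega^\circ$ is a separator. Conversely, deleting any separator splits $\Omega$ into two graphs meeting only in $I$. They can be drawn in the faces of $G_1$ bounded by $C$ and $C'$. So every separator gives a solution, and tightness selects the lightest. ∎

### 6.2 Proof of Theorem 2

**Step 1: remove pendant parts.** Suppose $Q$ is a connected set of nonterminals with $|N(Q)|\le2$, and $H[N[Q]]$ stays planar when $N(Q)$ is made a clique. Replace $Q$ by this clique.

This takes a minor and preserves the optimum in every context. Indeed, the two graphs have the same solutions avoiding $Q$, and a solution meeting $Q$ can instead delete one neighbour of $Q$, if there is one. Apply this rule exhaustively.

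**Step 2: compute a cover.** Compute the decomposition (T3). By Step 1, every leaf bag has a terminal that is in no other bag. Select all nodes of degree other than two, and one node containing each terminal. The selected nodes have total degree $O(|T|)$. Make their adhesion sets terminals as well. This divides $H$ into $O(|T|)$ pieces of two kinds.

A maximal path of unselected nodes gives a piece with at most four terminals. Enumerate its vertex sets $S$ of size at most four. Group them by the terminals they contain and by the invariant (T2) of the piece minus $S$. A tight set is the lightest in its group, so we obtain a cover of size $O(1)$.

A selected node gives the piece induced by its bag. If the bag has at most three vertices, take them all. Otherwise its torso $H^+$ is planar and 3-connected. Compute its sphere-cut decomposition (T4). Flag the edges of $H^+$ that are not in $H$, and one edge at each terminal, flagging at least two edges in all. There are $O(|T|)$ flags.

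The subtree spanned by the flagged leaves splits at its branching nodes into $O(|T|)$ paths. Each path gives a chain of nested discs. Consecutive boundary cycles share an edge, because the three regions at a tree node are pairwise adjacent. The resulting rings are pieces and together contain all unflagged edges. Take their covers from Lemma 14, and the ends of the flagged edges.

Together with $T$, these sets form a cover $Z$ of size $(|T|+w)^{O(1)}$. In every context that has a solution, the lightest solution is tight and so lies in $Z$.

**Step 3: shrink the rest.** We now preserve the planarity of $(H\cup K)-S$ for all contexts $K$ and all $S\subseteq Z$.

Fix an embedding of $H$. Call a connected subgraph of $H-Z$ *branching* if at least three of its faces contain vertices of $Z$. There are at most $|Z|$ disjoint branching subgraphs. Indeed, the incidence graph between such subgraphs and the faces of their union is a tree. Each of the subgraphs has degree at least three in the subtree spanned by the faces containing $Z$.

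By Lemma 5, we compute a set $Y$ of size $(|T|+w)^{O(1)}$ such that no component of $H-Z-Y$ is branching.

If such a component has sufficiently large constant treewidth, (T5) gives three of its cycles bounding disjoint discs, each with an edge of the component strictly inside. One of these discs contains no vertex of $Z$. Contract the edge in that disc. This changes only one bridge of the bounding cycle, and preserves both its attachments and its planarity together with the cycle. So the contraction is safe for all $K$ and $S$. It creates no branching component.

Repeat until $H-Z-Y$ has bounded treewidth, and apply (T6) with $X=Z\cup Y$. For each $i\ge1$, replace $(H[N[V_i]],N(V_i))$ by a smallest graph with the same invariant (T2). These graphs have bounded size. The result is the required $H'$. ∎

## 7. Proof of Theorem 1

By (T1), we may assume that $G$ has a tree decomposition of width $k^{O(1)}$. In this section a *solution* is a set of at most $k$ vertices whose deletion makes $G$ planar.

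**Step 1: build a modulator.** Apply Lemma 5 to connected nonplanar subgraphs. If there are $k+1$ disjoint ones, reject. Otherwise we get a set $X_0$ with $G-X_0$ planar.

For $i=0,1$, enlarge $X_i$ to $X_{i+1}$ as follows. For each $A\subseteq X_i$ with $|A|\le2$, apply Lemma 5 in $G-X_i$ to the connected sets $Q$ with $G[Q\cup A]$ nonplanar. If there are $k+1$ disjoint ones, every solution meets $A$. Otherwise add the hitting set to $X_{i+1}$.

Finally, enlarge $X_2$ to $X$. For each triple $A\subseteq X_2$, apply Lemma 5 in $G-X_2$ to the connected sets adjacent to all of $A$. If there are $k+3$ disjoint ones, every solution meets $A$, as otherwise a $K_{3,3}$ minor survives. If not, add the hitting set to $X$. We have $|X|=k^{O(1)}$.

For a component $C$ of $G-X$ and a set $A\subseteq N(C)\cap X_2$, put
$$H_{C,A}=G\big[(N[C]\setminus X_2)\cup A\big].$$

*Claim. If $S$ is a solution and $A=(N(C)\cap X_2)\setminus S$, then $|A|\le2$ and $H_{C,A}$ is planar.*

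The last round gives $|A|\le2$. The set $Q=N[C]\setminus X_2$ is connected. If $A\subseteq X_1$, planarity follows from the construction of $X_2$. If $A\cap X_0=\emptyset$, it follows from the planarity of $G-X_0$. Otherwise $A=\{x,y\}$ with $x\in X_0$ and $y\in X_2\setminus X_1$. Then $Q\cup\{y\}$ is connected in $G-X_1$, and planarity follows from the construction of $X_1$ for $\{x\}$. This proves the claim.

**Step 2: bound the number of components.** Mark components $C$ of $G-X$ by the following rules. If too few qualify for a rule, mark all that do.

- For each $A\subseteq X$ with $|A|\le3$, mark $k+2|X|+3$ components with $A\subseteq N(C)$.
- For each $A\subseteq X$ with $|A|\le2$, mark $k+2$ components with $A\subseteq N(C)$ for which $G[C\cup A]$, with $A$ made a clique, is nonplanar.

Delete all unmarked components. To see that this is safe, let $S$ be a solution of the reduced graph. We put the unmarked components $C$ back one at a time.

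Let $A=N(C)\setminus S$. By the first rule, $|A|\le2$, since otherwise a $K_{3,3}$ minor survives. The graph $G[C\cup A]$, with $A$ made a clique, is planar. Otherwise two components marked by the second rule avoid $S$ and give a nonplanar minor. So if $|A|\le1$, we can put $C$ back.

Suppose $A=\{a,b\}$. At least $2|X|+3$ marked components adjacent to both $a$ and $b$ avoid $S$. Any third vertex of $X\setminus S$ is adjacent to at most two of them. So two of them have $\{a,b\}$ as their entire surviving neighbourhood. Adding the edge $ab$ therefore preserves planarity, since the result is obtained by gluing two minors of the current graph along $ab$. We can then glue $C$ back along this edge.

Now $G-X$ has $k^{O(1)}$ components, and the claim still holds.

**Step 3: compress.** For each remaining $C$ and each $A$ with $|A|\le2$ and $H_{C,A}$ planar, apply Theorem 2 with terminals $V(H_{C,A})\setminus C$. Record the output $(H'_{C,A},Z_{C,A})$. Also record $k$, $G[X]$, $X_2$ and the sets $N(C)$. These data have $k^{O(1)}$ bits.

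Ask whether there is a set $S_0\subseteq X_2$ such that:

1. for every $C$, a graph was recorded for $A_C=(N(C)\cap X_2)\setminus S_0$;
2. the union of $G[X]-S_0$ and all the graphs $H'_{C,A_C}$ can be made planar by deleting at most $k-|S_0|$ vertices from $X\cup\bigcup_CZ_{C,A_C}$.

Suppose condition 1 holds. The graph $G-S_0$ is the union of $G[X]-S_0$ and the graphs $H_{C,A_C}$. Replace these one at a time using Theorem 2, moving deletions made outside the current piece into its context. This shows that condition 2 holds exactly when $S_0$ extends to a solution of $G$. By the claim, condition 1 holds for $S_0=S\cap X_2$ whenever $S$ is a solution. So the question is equivalent to the input instance.

The question is in NP with respect to the recorded data. Planar Vertex Deletion is NP-complete [14], so a polynomial-time reduction turns the data into an equivalent instance of size $k^{O(1)}$. ∎

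## 8. Proof of Theorem 4

We use the following theorem of Kratsch and Wahlström [13]. For fixed $s$, every graph with $t$ terminals has a set of $O(t^{s+1})$ vertices that contains, for each partition of the terminals into at most $s$ classes, a minimum vertex set separating the classes. Terminals may be deleted.

Among all multigraphs with the required cut values and total terminal degree at most $k$, choose $G$ with the fewest vertices. Every nonempty set $U$ of nonterminals has $|\delta U|\ge2$, since otherwise it could be removed. Edge multiplicities may be capped at $k$, so it suffices to bound the number of nonterminals.

Let $c$ be a large constant. Choose a nonempty set $\Delta$ of nonterminals maximizing $|\Delta|/|\delta\Delta|^c$, and put $L=|\delta\Delta|$. If $|\Delta|\le L^c$, there are at most $k^c$ nonterminals and we are done.

Otherwise mark all of $\Delta$ and identify the other vertices into a node $o$. Then (1) holds. Take $W$ from Lemma 6 with $\kappa=3$ and $\lambda=6$.

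Consider an optimal partition of $V(G)$ for any partition of the terminals. Moving all of $\Delta$ into one part shows that at most $L$ cut edges meet $\Delta$. So the traces of the parts on $\Delta$ have total boundary at most $3L$. At most six traces are big, meaning that their boundary exceeds $L/2$. Let $A$ be the union of the others. It satisfies condition (a).

For $W'\ni o$, put $U=A\setminus W'$ and $a=e(U,W')$. Moving $U$ into a single part creates at most $a$ new cut edges. By optimality, at most $a$ cut edges lie inside $U$, and at most $a$ edges join $U$ to each big trace outside $W'$. So (b) holds. For $W'=W$, Lemma 6 gives $a=O(1)$. Hence only a bounded number $s$ of parts meet $C=\Delta\setminus W$.

Form the graph consisting of $G[C]$ and the edges of $\delta C$, made pendant. Apply the cited theorem to its line graph, with $\delta C$ as the terminals. This gives a set $Z$ of $L^{O(1)}$ edges, independent of the partition, with exponent independent of $c$.

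Label each edge of $\delta C$ by the part containing its end in $C$. The old cut edges inside $C$ separate these labels, so some subset of $Z$ that is no larger does too. Remove this subset, and assign each component of $C$ the label of its remaining edges in $\delta C$, or any label if there are none. This gives an optimal partition that cuts no edge of $G[C]$ outside $Z$.

Since $|C|>L^c/2$, for large $c$ some edge of $G[C]$ lies outside $Z$. Contracting it preserves all cut values, contrary to the choice of $G$. ∎

## References

1. J. A. Bondy, U. S. R. Murty. *Graph Theory*. Springer, 2008, Chapter 10.
2. M. Bougeret, E. Brandwein, I. Sau. Kernelization dichotomies for hitting minors under structural parameterizations. STACS 2026. arXiv:2512.13210.
3. F. Dorn, E. Penninkx, H. L. Bodlaender, F. V. Fomin. Efficient exact algorithms on planar graphs: exploiting sphere cut decompositions. *Algorithmica*, 2010.
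4. F. V. Fomin, D. Lokshtanov, N. Misra, G. Philip, S. Saurabh. Hitting forbidden minors: approximation and kernelization. STACS 2011. arXiv:1010.1365.
5. F. V. Fomin, D. Lokshtanov, N. Misra, S. Saurabh. Planar $\mathcal F$-deletion: approximation, kernelization and optimal FPT algorithms. FOCS 2012.
6. A. Ghazy, J. Greilhuber, T. A. Hartmann. Exploring minimal blocking sets for kernelization lower bounds for $\mathcal F$-minor deletion. IPEC 2026. arXiv:2610.18719.
7. J. E. Hopcroft, R. E. Tarjan. Dividing a graph into triconnected components. *SIAM J. Comput.*, 1973.
8. B. M. P. Jansen, D. Lokshtanov, S. Saurabh. A near-optimal planarization algorithm. SODA 2014.
9. B. M. P. Jansen, A. Pieterse. Polynomial kernels for hitting forbidden minors under structural parameterizations. *Theoret. Comput. Sci.*, 2020.
10. B. M. P. Jansen, M. Pilipczuk, E. J. van Leeuwen. A deterministic polynomial kernel for odd cycle transversal and vertex multiway cut in planar graphs. STACS 2019. arXiv:1810.01136.
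11. B. M. P. Jansen, M. Włodarczyk. Lossy planarization: a constant-factor approximate kernelization for planar vertex deletion. STOC 2022. arXiv:2202.02174.
12. E. J. Kim, A. Langer, C. Paul, F. Reidl, P. Rossmanith, I. Sau, S. Sikdar. Linear kernels and single-exponential algorithms via protrusion decompositions. *ACM Trans. Algorithms*, 2016.
13. S. Kratsch, M. Wahlström. Representative sets and irrelevant vertices: new tools for kernelization. *J. ACM*, 2020.
14. J. M. Lewis, M. Yannakakis. The node-deletion problem for hereditary properties is NP-complete. *J. Comput. Syst. Sci.*, 1980.
15. J. K. Park, C. A. Phillips. Finding minimum-quotient cuts in planar graphs. STOC 1993.
16. M. Pilipczuk, M. Pilipczuk, P. Sankowski, E. J. van Leeuwen. Network sparsification for Steiner problems on planar and bounded-genus graphs. FOCS 2014. arXiv:1306.6593.
17. N. Robertson, P. D. Seymour. Graph minors XIII: the disjoint paths problem. *J. Combin. Theory B*, 1995.
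18. N. Robertson, P. D. Seymour, R. Thomas. Quickly excluding a planar graph. *J. Combin. Theory B*, 1994.
19. P. D. Seymour, R. Thomas. Call routing and the ratcatcher. *Combinatorica*, 1994.
20. M. Wahlström. Quasipolynomial multicut-mimicking networks and kernels for multiway cut problems. *ACM Trans. Algorithms*, 2022.
21. *Quasi-polynomial-sized vertex multicut-mimicking networks and kernelization for Vertex Multiway Cut.* arXiv:2611.07880, 2026.
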